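\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Lbb}{\mathbb L}
\newcommand{\Eb}{\mathbf E}
\newcommand{\Lb}{\mathbf L}
\newcommand{\Wb}{\mathbf W}
\newcommand{\msD}{\mathscr D}
\newcommand{\msF}{\mathscr F}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\Ree}{\operatorname{Re}}

\title{Self-adjointness of canonical bases in quantum cluster theory}
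\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the canonical basis of the quantum Teichm\"uller space of any marked surface acts by positive, essentially self-adjoint operators on the Fock--Goncharov Schwartz space, for every $\hbar>0$. The corresponding statement fails, for every $\hbar>0$, in all skew-symmetric quantum cluster algebras of infinite mutation type with polynomial theta functions. Our main tool is the calculus of form sums of De Commer, Schrader, Shapiro and Voigt.
\end{abstract}

\maketitle

\section*{Introduction}

Fock and Goncharov \cite{FG09} quantize a cluster variety by letting its algebra of regular functions, together with a modular dual copy, act by unbounded operators on a Hilbert space. The common domain of these operators is called the \emph{Schwartz space}. In the main examples the algebra has a canonical basis. For the Teichm\"uller space of a surface this basis is indexed by laminations and quantizes traces of holonomies \cite{FG06,AK17}, and in general it is given by theta functions \cite{GHKK18,DM21,MQ23}. Its elements are the natural observables of the theory. However, the construction only makes them formally symmetric. Whether they are \emph{essentially self-adjoint}, so that the quantization determines their spectral resolutions, has to our knowledge remained open. We refer to \cite{Kim21} for the role of self-adjointness in this theory.

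In this paper we answer the question for surfaces and for infinite mutation type, and the two answers are opposite. For every marked surface and every $\hbar>0$, each element of the canonical basis is essentially self-adjoint on the Schwartz space, with strictly positive closure. In fact every real polynomial in the length operators of a multicurve and their modular duals is essentially self-adjoint (Theorem \ref{TheoSurf}). The same method applies to the $q$-difference Toda Hamiltonians of types $A$, $D$, $E_6$ and $E_7$ (Theorem \ref{TheoToda}). On the other hand, consider a skew-symmetric quantum cluster algebra of infinite mutation type whose theta functions are Laurent polynomials. Then for every $\hbar>0$ some theta function is \emph{not} essentially self-adjoint on the Schwartz space (Theorem \ref{TheoWild}).

The closest earlier results construct particular self-adjoint operators. Kashaev \cite{Kas01} diagonalized the length operator of a non-separating curve, and Takhtajan and Faddeev \cite{TF15} developed its spectral theory. Teschner \cite{Tes07} constructed self-adjoint length operators for all simple closed curves, and proved that those of disjoint curves commute. Schrader and Shapiro \cite{SS18} diagonalized the Toda Hamiltonians in type $A$. So the existence of commuting self-adjoint realizations is known in these cases. What we prove is uniqueness, for all polynomials in these operators. Some care about domains is needed for this, since already a sum of two monomials fails to be essentially self-adjoint on the usual Gaussian test functions when $\hbar>1$ \cite{Rui05}.

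We build on an idea which De Commer, Schrader, Shapiro and Voigt \cite{DCSSV25} introduced to construct locally compact quantum groups. They read a sum of monomials as a \emph{form sum} of positive operators, and show that a mutation merges or splits the summands exactly, for every $\hbar$. We apply this along the infinite sequence of mutations given by the powers of a Dehn twist. The resulting identities between quadratic forms telescope, and force all but two commuting monomials of a length operator to tend to zero. In a distant seed one can then solve the resolvent equation approximately by functional calculus. The classical model for this argument is Moser's scattering theory for the Toda lattice \cite{Mos75}.

A connected quiver with at least three vertices either has infinite mutation type, or comes from a surface, or lies in one of eleven exceptional mutation classes \cite{FST12}. We do not treat the exceptional classes. Neither do we treat products of a basis element with the modular dual of an intersecting one.

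The paper is organized as follows.

In the \emph{first section}, we recall form sums and mutations, and define the Schwartz space.

In the \emph{second section}, we prove a general criterion for essential self-adjointness.

In the \emph{third section}, we verify the criterion for surfaces, and in the \emph{fourth section} for Toda Hamiltonians.

In the \emph{fifth section}, we construct the counterexamples in infinite mutation type.

In \emph{Appendix A}, we show that the actions defined in different seeds are compatible.

\textbf{Conventions and notations}: Throughout, $\hbar>0$. Inner products are linear in the second variable, and $\msD(\mathbf T)$ is the domain of an operator $\mathbf T$. For $\mathbf T$ positive self-adjoint we put $\mathbf T[\xi]=\|\mathbf T^{1/2}\xi\|^2$, with value $\infty$ if $\xi\notin\msD(\mathbf T^{1/2})$. The form sum is determined by
\[
(\mathbf S\boxplus\mathbf T)[\xi]=\mathbf S[\xi]+\mathbf T[\xi]\qquad\text{for all }\xi.
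\]
We use the entire cutoff function
\[
\chi(z)=\pi^{-1/2}\int_z^{\infty}e^{-t^2}\,dt .
\]
It satisfies $\chi(z)+\chi(-z)=1$, and $e^{cz}\chi(z)$ is bounded on horizontal strips for each $c\ge0$. For real $t$ we have $0\le1-\chi(t)\le\min(1,e^{t/2})$.

\section{Form sums and the Schwartz space}

\subsection{Entire vectors}

Let $V$ be a finite-dimensional real vector space with a skew-symmetric form $(-,-)$. An \emph{$\hbar$-representation} of $V$ is a strongly continuous family of unitaries $\pi(v)$ on a non-zero Hilbert space $\Hc$ with
\[
\pi(v+w)=e^{-\pi i\hbar(v,w)}\pi(v)\pi(w).
\]
As in \cite{DCSSV25}, we write $\pi(tv)=e^{it\mathbf v}$ and $\Eb(v)=e^{\mathbf v}$. The space of \emph{entire vectors} is $\Ec=\bigcap_{v\in V}\msD(\Eb(v))$.

\begin{lemma}\label{LemBasic}
Let $v,w\in V$.
\begin{enumerate}
\item Let $f$ be bounded and holomorphic on the closed strip between $\R$ and $\R-2\pi i\hbar(v,w)$. Then $f(\mathbf w)$ preserves $\msD(\Eb(v))$, and on this domain
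\[
\Eb(v)f(\mathbf w)=f(\mathbf w-2\pi i\hbar(v,w))\Eb(v).
\]
\item For $F\subseteq V$ finite, $\Ec$ is dense in $\bigcap_{u\in F}\msD(\Eb(u))$ for the sum of the graph norms.
\item Let $\xi\in\msD(\Eb(w))$. Then $\Eb(w)\xi\in\msD(\Eb(v))$ if and only if $\xi\in\msD(\Eb(v+w))$, and in that case
\[
\Eb(v)\Eb(w)\xi=e^{-\pi i\hbar(v,w)}\Eb(v+w)\xi.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), continue the identity $\pi(tv)f(\mathbf w)\xi=f(\mathbf w+2\pi\hbar t(v,w))\pi(tv)\xi$ analytically to $t=-i$.

Let $\Hc_0$ be the span of the vectors $\int g(y)\pi(y)\xi\,dy$, with $g$ a Gaussian on $V$ with complex centre. A shift of contour shows that $\Hc_0\subseteq\Ec$, that $\Hc_0$ is invariant under all $\Eb(u)$, and that the product formula of (3) holds on it, cf.\ \cite[Remark 1.13]{DCSSV25}. If $\xi\in\msD(\Eb(u))$, then by (1)
\[
\Eb(u)\int g(y)\pi(y)\xi\,dy=\int g(y)e^{2\pi\hbar(u,y)}\pi(y)\Eb(u)\xi\,dy.
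\]
Letting $g$ run through an approximate identity gives (2), and shows that $\Hc_0$ is a core for each $\Eb(u)$. Now (3) follows by pairing with $\Hc_0$.
\end{proof}

Let $\varphi=\varphi_\hbar$ be the quantum dilogarithm, normalized as in \cite{DCSSV25}. It has modulus one on $\R$, and satisfies
\begin{equation}\label{EqDilog}
\varphi(z-\pi i\hbar)=(1+e^z)\varphi(z+\pi i\hbar),\qquad \varphi_{1/\hbar}(z/\hbar)=\varphi_\hbar(z).
\end{equation}
The following is \cite[Proposition 1.14]{DCSSV25}, applied for both signs of the parameter. The middle case is trivial.

\begin{prop}\label{PropForm}
Let $e\in V$, and let $\Eb'(v)=\varphi(\mathbf e)^*\Eb(v)\varphi(\mathbf e)$. Then
\begin{align*}
\Eb(v)\boxplus\Eb(v+e)&=\Eb'(v)&&\text{if }(v,e)=1,\\
\Eb(v)&=\Eb'(v)&&\text{if }(v,e)=0,\\
\Eb(v)&=\Eb'(v)\boxplus\Eb'(v+e)&&\text{if }(v,e)=-1.
\end{align*}
\end{prop}

\subsection{Mutations}

Fix a lattice $\Lambda\subseteq V$ on which the form is rational.\begin{defn}
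A \emph{seed} $s$ consists of linearly independent vectors $e_1,\dots,e_n\in\Lambda$ with $(\Lambda,e_i)\subseteq\Z$, together with an $\hbar$-representation $\pi_s$ of $V$. Its \emph{mutation} $s'$ at $e=e_k$ is given by
\[
e_k'=-e,\qquad e_i'=e_i+\max(0,(e,e_i))\,e\quad(i\ne k),\qquad \pi_{s'}=\varphi(\mathbf e)^*\pi_s\,\varphi(\mathbf e).
\]
\end{defn}

We fix an initial seed, and consider all seeds obtained from it by sequences of mutations. They act on the same Hilbert space $\Hc$, and we write $\Eb_s(v)$ and $\Ec_s$ for their exponentials and entire vectors. The initial representation is arbitrary, so that both the representations of \cite{FG09} and the irreducible ones are covered.

Each seed has a quantum torus, with basis $X^v$ for $v\in\Lambda$ and product $X^vX^w=q^{-(v,w)}X^{v+w}$. Its coefficients are complex Laurent polynomials in a root of a formal variable $q$. The involution $*$ is antilinear, fixes $X^v$ and inverts $q$. The tori of $s$ and $s'$ are related by the following rules, where $r=|(v,e)|$:
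\begin{equation}\label{EqMut}
\begin{aligned}
X'^v&=X^v\textstyle\prod_{j=1}^r(1+q^{2j-1}X^e)&&\text{if }(v,e)\ge0,\\
X^v&=X'^v\textstyle\prod_{j=1}^r(1+q^{1-2j}X'^e)&&\text{if }(v,e)\le0.
\end{aligned}
\end{equation}
Let $\Lbb$ be the $*$-algebra of elements which are Laurent polynomials in every seed. If $A\in\Lbb$ has the expansion $\sum_vc_v(q)X^v$ in $s$, we define operators on $\Ec_s$ by
\[
A_s=\sum_vc_v(e^{\pi i\hbar})\Eb_s(v),\qquad \check A_s=\sum_vc_v(e^{\pi i/\hbar})\Eb_s(v/\hbar).
\]
The second is the \emph{modular dual} of the first.

\subsection{The Schwartz space}

\begin{prop}\label{PropSym}
Let $A\in\Lbb$, and let $s,s'$ be any two seeds. Then
\[
\langle A_s\xi,\eta\rangle=\langle\xi,(A^*)_{s'}\eta\rangle,\qquad \xi\in\Ec_s,\ \eta\in\Ec_{s'}.
\]
The same holds for the modular duals.
\end{prop}

This is a form of the intertwining theorem of \cite[Section 5]{FG09}. We give an independent proof in Appendix \ref{AppSym}.

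Put $\Dc=\sum_s\Ec_s$. By the proposition, the $A_s$ combine into a well-defined operator $A$ on $\Dc$, and the $\check A_s$ into an operator $\check A$. These generate a $*$-algebra $\Ac$ of operators on $\Dc$, the \emph{modular double}. An element of $\Ac$ is determined by its restriction to any one $\Ec_s$, since it has a densely defined adjoint.

\begin{defn}
The \emph{Schwartz space} is
\[
\Sc=\bigcap_{A\in\Ac}\msD\big((A|_\Dc)^*\big)\supseteq\Dc,
\]
with $A\in\Ac$ acting as the restriction of $(A^*|_\Dc)^*$.
\end{defn}

Fock and Goncharov take adjoints with respect to the Gaussian test functions of a single seed, which have the same graph closures as $\Ec_s$. Their intertwining theorem states that the resulting space and action do not depend on the seed, and this identifies their space with $\Sc$. We use their theorem only for this identification.

\begin{lemma}\label{LemPass}
If $A=A^*\in\Ac$ is essentially self-adjoint on a dense subspace $\Dc'\subseteq\Dc$, then it is so on $\Dc$ and on $\Sc$, with the same closure.
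\end{lemma}

\begin{proof}
We have $A|_{\Dc'}\subseteq A|_\Dc\subseteq A|_\Sc\subseteq(A|_{\Dc'})^*$, and the last operator is the closure of the first.
\end{proof}

\begin{remark}
One seed is not enough. Suppose $A\in\Lbb$ has the expansion $X^v+X^{v+e_k}$ in $s$, with $(v,e_k)=1$. It is a monomial in the adjacent seed, and so it is essentially self-adjoint on $\Sc$. For $\hbar>1$ it is not essentially self-adjoint on $\Ec_s$, see \cite{Rui05} and \cite[Remark 1.15]{DCSSV25}. Thus Gaussians need not be dense in $\Sc$ for the graph topology, and we never use such a density statement.
\end{remark}

\section{A criterion for essential self-adjointness}

\begin{defn}\label{DefEscape}
A \emph{frame} is a seed $s$ together with vectors $p_1,\dots,p_r,d_1,\dots,d_m\in V$ such that $(p_i,p_j)=0$ for all $i,j$. A family $\msF$ of frames is \emph{escaping} if the pairings among these $r+m$ vectors are the same in all its members, and if all $\xi$ in some dense subspace of $\Hc$ satisfy
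\begin{equation}\label{EqEscape}
\sup_{\msF}\,\sum_i\|\mathbf p_i\xi\|<\infty,\qquad \inf_{\msF}\,\sum_j\Eb_s(d_j)[\xi]=0.
\end{equation}
Here $\mathbf p_i$ is taken in the representation $\pi_s$. We call $A\in\Ac$ \emph{adapted} to $\msF$ if there is a finitely supported function $c$ on $\R^r\times\R_{\ge0}^m$ such that, in every frame of $\msF$,
\begin{equation}\label{EqAdapt}
A|_{\Ec_s}=\sum_{a,b}c(a,b)\,\Eb_s(a\cdot p+b\cdot d).
\end{equation}
\end{defn}

The vectors of a frame need not be linearly independent. By Lemma \ref{LemBasic}(3), the adapted elements form a $*$-subalgebra of $\Ac$.

\begin{lemma}\label{LemCut}
Let $\rho$ be a finite linear combination of Gaussians $e^{-\kappa|t-t_0|^2}$ on $\R^r$. In a frame, put
\[
Y_T=\chi(\mathbf d_1+T)\cdots\chi(\mathbf d_m+T),\qquad T\ge0.
\]
Then for $a\in\R^r$ and $b\in\R^m_{\ge0}$, the range of $\rho(\mathbf p)Y_T$ lies in $\msD(\Eb_s(a\cdot p+b\cdot d))$, and
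\[
\|\Eb_s(a\cdot p+b\cdot d)\rho(\mathbf p)Y_T\|\le Ce^{-T(b_1+\dots+b_m)}.
\]
The constant $C$ depends only on $\rho$, $a$, $b$ and the pairings.
\end{lemma}

\begin{proof}
Let $f$ be entire, with $f(z)$ and $e^{cz}f(z)$ bounded on horizontal strips. If $\xi\in\msD(\Eb(v))$, then parts (1) and (3) of Lemma \ref{LemBasic} give $f(\mathbf w)\xi\in\msD(\Eb(v+cw))$ and
\[
\|\Eb(v+cw)f(\mathbf w)\xi\|\le\sup_{t\in\R}\big|e^{ct}f(t-2\pi i\hbar(v,w))\big|\;\|\Eb(v)\xi\|.
\]
We may assume that $\rho$ is a single Gaussian, hence a product of functions of one variable. Apply the inequality to the factors of $\rho(\mathbf p)Y_T$ from right to left, starting with $v=0$. The factor $\chi(\mathbf d_j+T)$, with $c=b_j$, contributes a constant times $e^{-Tb_j}$.
\end{proof}

\begin{theorem}\label{TheoCrit}
Let $\msF$ be an escaping family, and let $A=A^*\in\Ac$ be adapted to it. Then $A$ is essentially self-adjoint on $\Dc_\msF=\sum_{s\in\msF}\Ec_s$, and hence on $\Dc$ and on $\Sc$.
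\end{theorem}

\begin{proof}
Let $\lambda=\pm i$, and let $\xi$ be a unit vector satisfying \eqref{EqEscape}. It suffices to show that $\xi$ lies in the closure of $(A-\lambda)\Dc_\msF$. Since $A=A^*$, we may replace the function $c$ in \eqref{EqAdapt} by its real part. Put $A_0(t)=\sum_ac(a,0)e^{a\cdot t}$, a real function on $\R^r$. Let $0<\varepsilon<1$.

By the first condition in \eqref{EqEscape}, there is a compactly supported continuous function $h_0\colon\R^r\to[0,1]$ with $\|h_0(\mathbf p)\xi-\xi\|\le\varepsilon$ in all frames. Convolve $h_0/(A_0-\lambda)$ with a narrow Gaussian, and replace the convolution integral by a Riemann sum. Both approximations converge uniformly after multiplication by any exponential. We so obtain a function $\rho$ as in Lemma \ref{LemCut} for which $h=(A_0-\lambda)\rho$ satisfies $|h-h_0|\le\varepsilon$. Hence $|h|\le2$, and $\|h(\mathbf p)\xi-\xi\|\le2\varepsilon$ in all frames.

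By Lemma \ref{LemCut}, we can apply the right hand side of \eqref{EqAdapt} term by term to $\rho(\mathbf p)Y_T\xi$. Let $\zeta$ be the result, minus $\lambda\rho(\mathbf p)Y_T\xi$. By Lemma \ref{LemBasic}(2), $\zeta$ lies in the closure of $(A-\lambda)\Ec_s$. The terms with $b=0$, together with the term in $\lambda$, add up to $h(\mathbf p)Y_T\xi$. By Lemma \ref{LemCut} we can fix $T$ so large that the other terms have total norm at most $\varepsilon$ in all frames.

Finally, the factors of $Y_T$ are contractions and $1-\chi(t)\le e^{t/2}$, so that
\[
\|Y_T\xi-\xi\|\le e^{T/2}\sum_j\Eb_s(d_j)[\xi]^{1/2}.
\]
By the second condition in \eqref{EqEscape}, this is at most $\varepsilon$ in some frame. In that frame $\|\zeta-\xi\|\le5\varepsilon$.
\end{proof}

\section{The canonical basis of quantum Teichm\"uller space}

\subsection{Triangulations and laminations}

Let $S$ be a compact connected oriented surface with a non-empty finite set of marked points, at least one on each boundary component, which admits an ideal triangulation. Interior marked points are called punctures. A \emph{curve} will be a simple closed curve which bounds neither a disc nor a once-punctured disc.

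For an ideal triangulation $\tau$, possibly with self-folded triangles, let $n_{ef}$ be the number of corners at which the edge $f$ follows the edge $e$ counterclockwise around the vertex. The space $V$ has a basis $x_e$ indexed by the edges, with $(x_e,x_f)=n_{ef}-n_{fe}$. The flip $\tau'$ of $\tau$ at $e$, with new edge $e'$, is given by
\begin{equation}\label{EqFlip}
x'_{e'}=-x_e,\qquad x'_f=x_f+n_{ef}x_e\quad(f\neq e),\qquad \pi_{\tau'}=\varphi(\mathbf x_e)^*\pi_\tau\,\varphi(\mathbf x_e).
\end{equation}
The $x_e$ for interior edges form a seed, up to a change of basis at self-folded triangles, and flips are mutations. We use two standard facts. By the pentagon identity, the operators $\pi_\tau(x_e)$ depend only on $\tau$, and not on the flips leading to it \cite{CF99,FG09,Kim21}. Any two triangulations containing a given system of arcs are joined by flips at other edges \cite{Hat91}.

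We let $\Lambda$ be the lattice generated by the $x_e$ and the exponents of the elements described next. Each curve $\gamma$ has a \emph{quantum trace} $L_\gamma=L_\gamma^*\in\Lbb$, and the traces of disjoint curves commute \cite{BW11}. In any triangulation the coefficients of $L_\gamma$ are Laurent polynomials in a root of $q$ with coefficients in $\Z_{\ge0}$, and at $q=1$ one recovers the trace of the holonomy along $\gamma$ \cite{AK17,CKKO20,MQ23}.

The elements of the \emph{canonical basis} have the form
\begin{equation}\label{EqBasis}
M\,T_{n_1}(L_{\gamma_1})\cdots T_{n_r}(L_{\gamma_r}),\qquad T_n(t+t^{-1})=t^n+t^{-n},
\end{equation}
where the $\gamma_i$ are disjoint and pairwise non-isotopic. The factor $M\in\Lbb$ accounts for loops around punctures and for arcs ending on the boundary. All we need about it is the following. There is a system $\beta$ of ideal arcs, disjoint from the $\gamma_i$, such that in every triangulation containing $\beta$ the expansion of $M$ is a monomial $X^u$, with $(u,x_e)=0$ for all interior edges $e\notin\beta$. If $S$ is closed, then $\beta$ is empty and $M$ is central.

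\subsection{Sectors and form sums}

Let $\gamma$ be a curve, and let $\alpha$ be a loop at a marked point which together with $\gamma$ bounds an annulus without further marked points. Cut $S$ along $\alpha$. On the side of the annulus we get a boundary component with one marked point, and we call the angle at this point the \emph{sector}.

Let $\tau$ be a triangulation containing $\alpha$. The sector contains half-edges $f_1,\dots,f_k$, in counterclockwise order, which divide it into corners $c_0,\dots,c_k$. We use the same letter for a half-edge and its edge, and put $f_0=f_{k+1}=\alpha$. Let $o_j$ be the side opposite to $c_j$. The corners $c_0$ and $c_k$ belong to the triangle on $\alpha$, so that $o_0=f_k$ and $o_k=f_1$. Put
\[
v_j=\tfrac12\big(x_{f_1}+\dots+x_{f_j}-x_{f_{j+1}}-\dots-x_{f_k}\big),\qquad 0\le j\le k.
\]
These vectors are characterized by $v_j-v_{j-1}=x_{f_j}$ and $v_0+v_k=0$.

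The curve $\gamma$ crosses $f_1,\dots,f_k$. It turns one way at $c_1,\dots,c_{k-1}$, and the other way in the triangle on $\alpha$. So the trace of its holonomy is $\sum_jX^{v_j}$ \cite[Section 12]{FG06}. A $*$-invariant coefficient which is positive in the above sense and equals $1$ at $q=1$ is equal to $1$. Hence also
\begin{equation}\label{EqChain}
L_\gamma=\sum_{j=0}^kX^{v_j}.
\end{equation}
We introduce the form sums
\[
\Lb_\alpha=\Eb_\tau(v_0)\boxplus\dots\boxplus\Eb_\tau(v_k),\qquad \Wb(f_j)=\Eb_\tau(v_0)\boxplus\dots\boxplus\Eb_\tau(v_{j-1}).
\]
Up to a common factor, their classical limits are horocyclic lengths, or potentials in the sense of \cite{GS15}. The next lemma is an analogue of the mutation invariance of partition functions in \cite[Section 2.3]{DCSSV25}.

\begin{lemma}\label{LemInv}
The operator $\Lb_\alpha$ is the same for all triangulations containing $\alpha$. For a half-edge $f$ in the sector, $\Wb(f)$ is the same for all triangulations containing $\alpha$ and $f$.
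\end{lemma}

\begin{proof}
Write $\delta_f$ for the functional $x_e\mapsto\delta_{ef}$. We claim that
\begin{equation}\label{EqPair}
(v_j,-)=\delta_{f_j}+\delta_{f_{j+1}}-\delta_{o_j}-\delta_\alpha .
\end{equation}
At its end in the sector, $f_j$ is preceded by $f_{j-1}$ and followed by $f_{j+1}$. At its other end it is preceded by $o_j$ and followed by $o_{j-1}$. Thus
\[
(x_{f_j},-)=\delta_{f_{j+1}}-\delta_{f_{j-1}}+\delta_{o_{j-1}}-\delta_{o_j},
\]
and the two sides of \eqref{EqPair} have the same increments in $j$. Both sides take opposite values at $j=0$ and $j=k$, which proves the claim.

Now flip an edge $e\ne\alpha$. Each of the two adjacent triangles has $e$ as exactly one of its sides. By \eqref{EqPair} and Proposition \ref{PropForm}, the corners of the sector behave in one of three ways.
\begin{itemize}
\item If $f_j=e$, then $(v_{j-1},x_e)=1$ and $v_j=v_{j-1}+x_e$. The corners $c_{j-1},c_j$ merge, and $\Eb_\tau(v_{j-1})\boxplus\Eb_\tau(v_j)=\Eb_{\tau'}(v_{j-1})$. We give the new corner the vector $v_{j-1}$.
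\item If $o_j=e$, then $(v_j,x_e)=-1$. The corner $c_j$ splits, and $\Eb_\tau(v_j)=\Eb_{\tau'}(v_j+x_e)\boxplus\Eb_{\tau'}(v_j)$. We give the new corners the vectors $v_j+x_e$ and $v_j$, in this order.
\item For all other corners $\Eb_\tau(v_j)=\Eb_{\tau'}(v_j)$, and we keep the vector $v_j$.
\end{itemize}
It remains to see that these are the vectors attached to $\tau'$. Across a new half-edge they increase by $-x_e=x'_{e'}$. Across a surviving half-edge $f_j$ they increase by
\[
x_{f_j}+(\delta_{e,f_{j-1}}+\delta_{e,o_j})x_e=x_{f_j}+n_{ef_j}x_e=x'_{f_j}.
\]
The first and the last vector add up to $(\delta_{e,o_0}-\delta_{e,f_k})x_e=0$. So $\Lb_\alpha$ is unchanged by the flip, and so is $\Wb(f)$ for each surviving $f$. The lemma now follows from \cite{Hat91}.
\end{proof}

A mapping class $g$ carries the sector of $(\tau,\alpha,\gamma)$ to that of $(g\tau,g\alpha,g\gamma)$. We use the same symbols $v_j$ for the corresponding vectors of $g\tau$.

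\begin{lemma}\label{LemTele}
One of the two Dehn twists $D$ along $\gamma$ satisfies
\[
\sum_{n\ge0}\;\sum_{j=1}^{k-1}\Eb_{D^n\tau}(v_j)[\xi]\le\Lb_\alpha[\xi],\qquad\xi\in\Hc.
\]
\end{lemma}

\begin{proof}
Both twists fix $\alpha$. We show that for one of them, either $Df_1=f_k$, or the arc of $Df_1$ is disjoint from that of $f_k$ and $Df_1$ comes later in the sector. Consider the third corner of the triangle on $\alpha$.

Suppose this corner is not in the sector. Then $f_k$ is obtained from $f_1$ by sliding its end once along $\alpha$, and the other end is not moved by the twist. So $Df_1=f_k$.

Suppose it is in the sector. Then the arcs of $f_1$ and $f_k$ are loops $\beta_0$ and $\beta_1$. At the third corner $\beta_1$ follows $\beta_0$, so both ends of $\beta_0$ precede both ends of $\beta_1$. A regular neighbourhood of the triangle in the cut surface is therefore a disc with two holes and outer boundary $\alpha$, in which $\beta_0$ and $\beta_1$ surround one hole each. Let $\sigma$ be the half twist of this disc with $\sigma\beta_0=\beta_1$. Its square acts on these loops as a Dehn twist $D$ along $\gamma$. Applying $\sigma$ to the pair $(\beta_0,\beta_1)$, we see that $D\beta_0=\sigma\beta_1$ is disjoint from $\beta_1$ and comes after it.

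In both cases some triangulation contains $\alpha$, $f_k$ and $Df_1$. By Lemma \ref{LemInv},
\[
\Eb_{D\tau}(v_0)[\xi]=\Wb(Df_1)[\xi]\ge\Wb(f_k)[\xi]=\Eb_\tau(v_0)[\xi]+\sum_{j=1}^{k-1}\Eb_\tau(v_j)[\xi].
\]
The same inequality holds with $D^n\tau$ in place of $\tau$. Sum over $n$, and use that $\Eb_{D^n\tau}(v_0)[\xi]\le\Lb_\alpha[\xi]$ for all $n$.
\end{proof}

\subsection{Essential self-adjointness}

\begin{prop}\label{PropOne}
The closure of $L_\gamma|_\Dc$ is $\Lb_\alpha$. In particular, $\Lb_\alpha$ depends only on $\gamma$.
\end{prop}

\begin{proof}
Take the frames $(D^n\tau;\,v_0;\,v_1,\dots,v_{k-1})$ for $n\ge0$. Let $\xi\in\Ec_\tau$, so that $\Lb_\alpha[\xi]<\infty$. Since $v_k=-v_0$, Lemma \ref{LemInv} gives $\Eb_{D^n\tau}(\pm v_0)[\xi]\le\Lb_\alpha[\xi]$. Together with Lemma \ref{LemTele}, this shows that the family is escaping. By \eqref{EqChain}, $L_\gamma$ is adapted to it, and so it is essentially self-adjoint on $\sum_n\Ec_{D^n\tau}$. On each of these spaces $L_\gamma$ agrees with the self-adjoint operator $\Lb_\alpha$. Now apply Lemma \ref{LemPass}.
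\end{proof}

\begin{theorem}\label{TheoSurf}
Let $S$ be a marked surface and $\hbar>0$. Let $M$ and $\gamma_1,\dots,\gamma_r$ be as in \eqref{EqBasis}. Then the operators
\[
M,\ \check M,\ L_{\gamma_1},\ \check L_{\gamma_1},\ \dots,\ L_{\gamma_r},\ \check L_{\gamma_r}
\]
commute, and every real polynomial in them is essentially self-adjoint on $\Dc$ and on $\Sc$. The closures of these polynomials strongly commute. In particular, every element of the canonical basis is essentially self-adjoint on $\Sc$, and its closure is strictly positive.
\end{theorem}

\begin{proof}
We first choose loops $\alpha_i$ for the $\gamma_i$ which are disjoint from each other and from $\beta$. Cut $S$ along $\beta$ and along the loops chosen so far. Every component has a marked point. So one of the remaining curves can be joined to a marked point by a path avoiding the other remaining curves, and pushing it along this path gives the next loop. Complete $\beta$ and the $\alpha_i$ to a triangulation $\tau$. Write $v^{(i)}_0,\dots,v^{(i)}_{k_i}$ for the vectors of $\gamma_i$, and $X^u$ for the expansion of $M$.

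Since the $L_{\gamma_i}$ commute for formal $q$, so do their lowest monomials. Hence the $v_0^{(i)}$ are pairwise orthogonal, and by \eqref{EqPair} all pairings among the $v^{(i)}_j$ are integers. The vector $u$ is orthogonal to all $v_j^{(i)}$, as no arc of $\beta$ enters a sector. Now $\Eb(v)$ and $\Eb(w/\hbar)$ commute on $\Ec$ whenever $(v,w)\in\Z$. So the listed operators commute on $\Ec_\tau$, and hence on $\Dc$.

Let $D_i$ be the twist along $\gamma_i$ from Lemma \ref{LemTele}. For $\mathbf n\in\Z_{\ge0}^r$ put $\tau_{\mathbf n}=D_1^{n_1}\cdots D_r^{n_r}\tau$. We form a frame on $\tau_{\mathbf n}$ whose vectors $p$ are $u$ and the $v_0^{(i)}$, and whose vectors $d$ are the $v_j^{(i)}$ with $0<j<k_i$. The twists fix $\beta$ and all $\gamma_i$. So the pairings do not depend on $\mathbf n$, and the listed operators are adapted.

Let $\xi\in\Ec_\tau$. The operator $\Eb_{\tau_{\mathbf n}}(u)$ is the closure of $M$, by Lemma \ref{LemPass}, and so it does not depend on $\mathbf n$. By Proposition \ref{PropOne}, the form sum of $\gamma_i$ in $\tau_{\mathbf n}$ does not depend on $\mathbf n$ either. Hence
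\[
\Eb_{\tau_{\mathbf n}}(\pm v_0^{(i)})[\xi]\le\langle\xi,L_{\gamma_i}\xi\rangle,
\]
and the first condition in \eqref{EqEscape} holds. For the second, apply Lemma \ref{LemTele} to $\gamma_i$, keeping the exponents of the other twists fixed. Summing over a box gives
\[
\sum_{\mathbf n\in[0,R)^r}\;\sum_{i=1}^r\;\sum_{0<j<k_i}\Eb_{\tau_{\mathbf n}}(v_j^{(i)})[\xi]\le R^{r-1}\sum_{i=1}^r\langle\xi,L_{\gamma_i}\xi\rangle
\]
for every positive integer $R$. The box has $R^r$ points, so the infimum in \eqref{EqEscape} is zero. Theorem \ref{TheoCrit} now gives essential self-adjointness.

If $A$ and $B$ are two of the polynomials, then $A^2+B^2$ is essentially self-adjoint on the invariant domain $\Dc$. By Nelson's theorem \cite[Corollary 9.2]{Nel59}, their closures strongly commute. The closure of \eqref{EqBasis} is therefore given by joint functional calculus. It is strictly positive, because $\Lb_\alpha\ge\Eb_\tau(v_0)\boxplus\Eb_\tau(-v_0)\ge2$ and $T_n\ge2$ on $[2,\infty)$.
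\end{proof}

\begin{remark}
One can also define the Schwartz space using only those elements of $\Lbb$ whose exponents are integral combinations of the $x_e$. Since $\Dc$ is already a core, the proof of Lemma \ref{LemPass} gives the same conclusion for the basis elements of this smaller algebra.
\end{remark}

\section{Toda Hamiltonians}

Let $C$ be a Cartan matrix of type $A$, $D$, $E_6$ or $E_7$, with simple roots $\alpha_j$ normalized by $\langle\alpha_i,\alpha_j\rangle=C_{ij}$. Suppose that among the vectors of a seed $s_0$ there are $e_j$ and $f_j$ with
\[
(e_i,e_j)=(f_i,f_j)=0,\qquad (e_i,f_j)=C_{ij}.
\]
Define a linear map $\mu\mapsto p_\mu$ from the real span of the roots to $V$ by $p_{\alpha_j}=-e_j-f_j$. Then $(p_\mu,p_\nu)=0$ and $(p_\mu,e_j)=\langle\mu,\alpha_j\rangle$.

Mutating at all $e_j$ gives a seed of the same shape and with the same $p_\mu$, in which $(e_j,f_j)$ is replaced by $(e_j-p_{\alpha_j},-e_j)$. By iteration we obtain seeds $s_n$ with vectors $e_j^{(n)}=e_j-np_{\alpha_j}$.

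\begin{defn}
An element of $\Lbb$ is a \emph{Toda Hamiltonian} if its expansion in each $s_n$ is
\[
\sum_{\mu,\;b\ge0}c(\mu,b)\,X^{p_\mu+b\cdot e^{(n)}},
\]
with coefficients independent of $n$.
\end{defn}

The basic examples are the $q$-difference Toda Hamiltonians. In type $A$ they quantize the traces of the holonomy along a curve in higher Teichm\"uller theory, and $s_n\mapsto s_{n+1}$ is the Dehn twist \cite{SS25}.

\begin{theorem}\label{TheoToda}
Every element $A=A^*$ of the algebra generated by the Toda Hamiltonians and their modular duals is essentially self-adjoint on $\Dc$ and on $\Sc$.
\end{theorem}

\begin{proof}
Let $\Omega$ be the Weyl orbit of a minuscule weight. For $\mu\in\Omega$ put
\[
J^\pm(\mu)=\{j\mid\langle\mu,\alpha_j\rangle=\pm1\}.
\]
The roots indexed by $J^\pm(\mu)$ are pairwise orthogonal, since otherwise $\mu$ would pair to $\pm2$ with a root. Write $\alpha_J=\sum_{j\in J}\alpha_j$, and similarly $e_J^{(n)}$. Then $(\mu,J)\mapsto(\mu+\alpha_J,J)$ is a bijection from the pairs with $J\subseteq J^-(\mu)$ onto the pairs with $J\subseteq J^+(\mu)$.

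Fix $\xi\in\Ec_{s_0}$, and put $a_n(\mu,J)=\Eb_{s_n}(p_\mu+e_J^{(n)})[\xi]$ for $J\subseteq J^+(\mu)$. The mutations leading from $s_n$ to $s_{n+1}$ commute. By Proposition \ref{PropForm}, those in $J^+(\mu)$ merge the monomials belonging to $\mu$ into a single one, those in $J^-(\mu)$ split it again, and the others have no effect. As $p_\mu+e_J^{(n)}=p_{\mu+\alpha_J}+e_J^{(n+1)}$, we obtain
\[
\sum_{J\subseteq J^+(\mu)}a_n(\mu,J)=\sum_{J\subseteq J^-(\mu)}a_{n+1}(\mu+\alpha_J,J).
\]
So $\sum_{\mu,J}a_n(\mu,J)$ is finite and independent of $n$. In particular the $\Eb_{s_n}(p_\mu)[\xi]$ are bounded for $\mu\in\Omega$. The convex hull of $\Omega$ is a neighbourhood of $0$, so the norms $\|\mathbf p_{\alpha_i}\xi\|$ are bounded as well.

Let $\operatorname{ht}$ be the linear function with $\operatorname{ht}(\alpha_j)=1$. The sequence $\Phi_n=\sum_{\mu,J}\operatorname{ht}(\mu)a_n(\mu,J)$ is bounded, and
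\[
\Phi_{n+1}-\Phi_n=\sum_{\mu,J}|J|\,a_{n+1}(\mu,J).
\]
Hence $a_n(\mu,J)\to0$ whenever $J\neq\emptyset$. For each $j$ choose $\mu_j\in\Omega$ with $j\in J^+(\mu_j)$. Then the frames $(s_n;\,p_{\alpha_i};\,p_{\mu_j}+e_j^{(n)})$ form an escaping family. The Toda Hamiltonians and their duals are adapted to it, and Theorem \ref{TheoCrit} applies.
\end{proof}

\section{Quivers of infinite mutation type}

In this section we make two assumptions, both invariant under mutation.
\begin{itemize}
\item[(H1)] The map $\Lambda\to\Z^n$, $v\mapsto((v,e_i))_i$, is surjective.
\item[(H2)] The quantum theta functions $\vartheta_v$, $v\in\Lambda$, are Laurent polynomials, and so lie in $\Lbb$.
\end{itemize}
Condition (H1) holds for every skew-symmetric quantum cluster algebra in the sense of \cite{BZ05}. Here $\Lambda$ is the lattice of Laurent monomials in a cluster, the $e_i$ are the columns of the exchange matrix, and the form is rescaled so that the cluster variables are dual to the $-e_i$. Condition (H2) holds, for example, if the quiver has a maximal green sequence \cite{GHKK18,DM21}.

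\subsection{Theta functions with three terms}

We recall from \cite{GHKK18,DM21} that
\[
\vartheta_v=X^v+\sum_{0\neq d\in\Z_{\ge0}^n}c_d\,X^{v+d\cdot e},\qquad c_d=c_d^*\in\Z_{\ge0}[q^{\pm1}],
\]
and that $\vartheta_v=X^v$ if $(v,e_i)\le0$ for all $i$. At $q=1$ the structure constants are non-negative, and the $c_d$ count broken lines in $\R^n$ ending at a generic point of the positive orthant. A segment with exponent $v'$ has velocity $((v',e_i))_i$. A broken line can bend only at walls, which lie in hyperplanes $d\cdot\theta=0$ with $d\in\Z_{\ge0}^n$, and a bend adds a positive multiple of $d\cdot e$ to the exponent.

The next lemma is an instance of the known behaviour of theta functions under freezing, cf.\ \cite{CMMM25}. We include a proof.

\begin{lemma}\label{LemTheta}
Suppose $(e_1,e_2)=m\ge3$ in some seed. Then there is $u\in\Lambda$ with $(u,e_1)=1$ and $(u,e_2)=1-m$ such that
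\[
\vartheta_u=X^u+X^{u+e_1}+X^{u+e_1+e_2}.
\]
\end{lemma}

\begin{proof}
By positivity and $*$-invariance of the $c_d$, it is enough to work at $q=1$. By (H1) there is $u_0$ with the two required pairings. There is also $w$ with $(w,e_1)=(w,e_2)=0$ and $(w,e_i)=-1$ for $i\ge3$. Put $u_t=u_0+tw$ for $t\in\Z_{\ge0}$.

The product $X^w\vartheta_{u_t}=\vartheta_w\vartheta_{u_t}$ is a non-negative combination of theta functions which contains $\vartheta_{u_{t+1}}$. So each coefficient $c_d$ is non-increasing in $t$. By (H2), there is a bound $B$, independent of $t$, such that only $d$ with $\sum_id_i\le B$ occur.

Follow a contributing broken line backwards from its endpoint, for time $\sigma$. Its position $\theta$ satisfies
\[
\theta_1,\theta_2>-K\sigma,\qquad \theta_i>(t-K)\sigma\quad(i\ge3),
\]
with $K$ independent of $t$. Take $t>K(B+1)$. Then $d\cdot\theta>0$ whenever $\sum_id_i\le B$ and $d_i>0$ for some $i\ge3$. So the line bends only at walls with $d$ supported on $\{1,2\}$. These walls are pulled back from the scattering diagram of the subquiver on $\{1,2\}$ \cite{Mul16}. Hence $\vartheta_{u_t}$ has the same coefficients as the corresponding theta function in rank two. By \cite{CGM17}, the latter is the greedy element
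\[
\frac{a_2^m+1+a_1^m}{a_1a_2},
\]
where $a_1,a_2$ are the cluster variables. Its three terms have $d=0$, $(1,0)$ and $(1,1)$.
\end{proof}

\subsection{Failure of essential self-adjointness}

\begin{theorem}\label{TheoWild}
Assume \textup{(H1)} and \textup{(H2)}. If $\hbar(m-2)>1$, the theta function $\vartheta_u$ of Lemma \ref{LemTheta} is not essentially self-adjoint on $\Sc$. Consequently, if the quiver has infinite mutation type, then for every $\hbar>0$ some theta function is not essentially self-adjoint on $\Sc$.
\end{theorem}

\begin{proof}
An infinite mutation class contains seeds with $|(e_i,e_j)|$ arbitrarily large, so the second statement follows from the first. We show that the adjoint of $\vartheta_u|_\Sc$ is not symmetric. All operators are taken in the seed $s$ of Lemma \ref{LemTheta}.

The plane $V_2$ spanned by $e_1,e_2$ is symplectic, so $V=V_2\oplus V_2^\perp$. Let $x\in V_2$ be determined by $(x,e_1)=(x,e_2)=1-m/2$, and put $y=(e_1+e_2)/2$. Comparing pairings with $e_1$ and $e_2$, we find $z\in V_2^\perp$ such that the exponents of $\vartheta_u$ are
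\[
z+x-y,\qquad z-\tfrac{2}{m-2}\,x,\qquad z+x+y.
\]
By the Stone--von Neumann theorem, $\Hc=L^2(\R)\otimes\mathcal K$, where $V_2^\perp$ acts on $\mathcal K$, where $\mathbf x$ is multiplication by the coordinate $t$, and where $\Eb(y)$ is the shift $t\mapsto t-i\beta$ with $\beta=\pi\hbar(m-2)$. On tensor products of entire vectors, $\vartheta_u$ acts as $O\otimes\Eb(z)$, with
\[
(O\psi)(t)=e^{t/2}\big(\phi(t-i\beta)+\phi(t+i\beta)\big)+e^{-2t/(m-2)}\psi(t),\qquad \phi(t)=e^{t/2}\psi(t).
\]
This is a three-term operator of the kind studied in \cite{KM16}. We use the same formula for any entire function $\psi$.

Put $\mu=\pi/2\beta$, so that $\mu<1/2$ by assumption, and let
\[
\phi(t)=\chi(-t)\big(e^{\mu t}+ie^{-\mu t}\big),\qquad \psi(t)=e^{-t/2}\phi(t).
\]
Then $\psi\in L^2(\R)$. As $\cos(\beta\mu)=0$, the function $\phi(t-i\beta)+\phi(t+i\beta)$ has Gaussian decay at both ends, and so $O\psi\in L^2(\R)$. Put $\phi^\sharp(t)=\overline{\phi(\bar t)}$ and
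\[
G(t)=\phi^\sharp(t-i\beta)\phi(t)-\phi^\sharp(t)\phi(t-i\beta).
\]
Direct substitution shows that, uniformly in horizontal strips, $G\to0$ rapidly as $\Ree t\to-\infty$ and $G\to4$ as $\Ree t\to+\infty$. By Cauchy's theorem,
\begin{equation}\label{EqFlux}
2i\Imm\langle\psi,O\psi\rangle=\int_\R\big(G(t+i\beta)-G(t)\big)\,dt=4i\beta.
\end{equation}

Let $\eta\in\mathcal K$ be a non-zero entire vector, and let $f\in\Sc$. The functions $\psi_\varepsilon=e^{-\varepsilon t^2}\psi$ are entire vectors, so $\psi_\varepsilon\otimes\eta\in\Ec_s$ and
\begin{equation}\label{EqTest}
\langle\psi_\varepsilon\otimes\eta,\vartheta_uf\rangle=\langle O\psi_\varepsilon\otimes\Eb(z)\eta,f\rangle .
\end{equation}
By (H1) there is $w\in\Lambda$ with $(w,e_i)=-m$ for all $i$. Then $X^w=\vartheta_w\in\Lbb$, and since $\Ec_s$ is a core for $\Eb(w)$ we have $f\in\msD(\Eb(w))$. Moreover $w=cx+z'$, with $c=2m/(m-2)$ and $z'\in V_2^\perp$. So the right hand side of \eqref{EqTest} equals
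\[
\big\langle e^{-ct}O\psi_\varepsilon\otimes\Eb(-z')\Eb(z)\eta,\ \Eb(w)f\big\rangle .
\]
Uniformly for $0<\varepsilon\le1$, the functions $O\psi_\varepsilon$ are bounded by a multiple of $e^t$ for $t\ge0$, and have Gaussian decay for $t\le0$. As $c>1$, dominated convergence gives $e^{-ct}O\psi_\varepsilon\to e^{-ct}O\psi$ in $L^2(\R)$. Letting $\varepsilon\to0$, we get
\[
\langle\psi\otimes\eta,\vartheta_uf\rangle=\langle O\psi\otimes\Eb(z)\eta,f\rangle,\qquad f\in\Sc.
\]
Thus $\Psi=\psi\otimes\eta$ lies in the domain of $(\vartheta_u|_\Sc)^*$, and by \eqref{EqFlux}
\[
\Imm\big\langle\Psi,(\vartheta_u|_\Sc)^*\Psi\big\rangle=2\beta\,\langle\eta,\Eb(z)\eta\rangle>0. \qedhere
\]
\end{proof}

The proof tests only against $\Ec_s$. It therefore applies equally to the Schwartz space defined by the single seed $s$.

\appendix

\section{Proof of Proposition \ref{PropSym}}\label{AppSym}

We prove the identity for small $\hbar$, and then continue analytically in $\hbar$. This method of continuation is used for the pentagon identity in \cite{FKV01} and \cite[Appendix B]{DCSSV25}.

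We work in the representation $\pi=\pi_s$, with entire vectors $\Ec$. Join $s$ to $s'$ by a chain of mutations and their inverses. Then $\pi_{s'}=K^*\pi K$ and $\Ec_{s'}=K^*\Ec$, where $K$ is a product of factors $\varphi(\mathbf c)^{\pm1}$, with vectors $c$ that do not depend on $\hbar$. Let $P$ and $P'$ be the expansions of $A$ in $s$ and in $s'$, both evaluated in $\pi$. We must show that
\begin{equation}\label{EqGoal}
\langle KP\xi,\zeta\rangle=\langle K\xi,P'^*\zeta\rangle,\qquad\xi,\zeta\in\Ec.
\end{equation}

\emph{Analyticity.} For $b>0$, replace $\pi$ by the $b^2$-representation $v\mapsto\pi(bv/\sqrt\hbar)$, which has the same entire vectors. Then $P\xi$ and $P'^*\zeta$ are real-analytic in $b$. The factors of $K$ become $e_b(\mathbf c/2\pi\sqrt\hbar)^{\pm1}$, where $e_b(t)=\varphi_{b^2}(2\pi bt)$ and $\mathbf c$ is fixed.

The map $b\mapsto e_b\in C_b(\R)$ is real-analytic. Indeed, for $t\le0$ this is read off from the formula
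\[
e_b(t)=\exp\left(\frac14\int_{\R+i\delta}\frac{e^{-2ity}}{\sinh(by)\sinh(y/b)}\,\frac{dy}{y}\right),\qquad\delta>0\text{ small},
\]
and for $t\ge0$ it follows from $e_b(t)e_b(-t)=e_b(0)^2e^{\pi it^2}$. So both sides of \eqref{EqGoal} are real-analytic in $b$, and we may assume that $\hbar$ is as small as we wish.

\emph{Small $\hbar$.} Choose a norm on $V$, and put $\Hc_R=\bigcap_{|v|\le R}\msD(\Eb(v))$. On the strip $|\Imm z|\le\pi$, the functions $\varphi^{\pm1}$ are holomorphic and bounded by a constant times $e^{|\Ree z||\Imm z|/2\pi\hbar}$ \cite[Proposition A.2]{DCSSV25}.

Suppose $\kappa=|(v,c)|\le1/2\hbar$. For $f=\varphi^{\pm1}$ write
\[
f=e^{\kappa z}f_++e^{-\kappa z}f_-,\qquad f_\pm(z)=e^{\mp\kappa z}\chi(\mp z)f(z).
\]
Both $f_\pm$ are bounded on $|\Imm z|\le2\pi\hbar\kappa$. So by Lemma \ref{LemBasic} there is a constant $K_0\ge1$, independent of $\hbar$, with the following property. For each $R$ and all sufficiently small $\hbar$, the operators $\varphi(\mathbf c)^{\pm1}$ map $\Hc_{K_0R}$ into $\Hc_R$, and on $\Hc_{K_0R}$ we have
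\[
\Eb(v)\varphi(\mathbf c)^{\pm1}=\varphi(\mathbf c-2\pi i\hbar(v,c))^{\pm1}\Eb(v),\qquad|v|\le R.
\]
For $v\in\Lambda$ we can now apply \eqref{EqDilog}. With the upper sign and $(v,c)\ge0$ this gives the first rule of \eqref{EqMut}, and with the lower sign and $(v,c)\le0$ it gives the second.

Consider one mutation of the chain, and decompose the two expansions of $A$ according to the value of $(v,c)$. Corresponding components are related by the first rule if this value is non-negative, and by the second if it is negative. Hence $\varphi(\mathbf c)$ intertwines the two expansions on $\Hc_R$, provided $R$ is large and then $\hbar$ is small. Since the chain is finite and $\xi$ lies in every $\Hc_R$, we get $KP\xi=P'K\xi$ for small $\hbar$. Here $K\xi$ lies in the domain of each term of $P'$, so \eqref{EqGoal} follows.

Finally, $v\mapsto\pi(v/\hbar)$ is a $1/\hbar$-representation, and by \eqref{EqDilog} it has the same mutation unitaries. This gives the statement for the modular duals. \qed

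\end{document}
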